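\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\L{\mathbb L}
\def\cC{\mathcal C}
\def\cE{\mathcal E}
\def\cN{\mathcal N}
\def\cV{\mathcal V}
\def\cW{\mathcal W}
\def\cX{\mathcal X}
\def\cY{\mathcal Y}
\def\fg{\mathfrak g}
\def\fk{\mathfrak k}
\def\fs{\mathfrak s}
\def\bG{\mathbf G}
\def\Fr{\operatorname{Fr}}
\def\GL{\operatorname{GL}}
\def\Aut{\operatorname{Aut}}
\def\Kill{\operatorname{Kill}}
\def\ch{\operatorname{ch}}
\def\supp{\operatorname{supp}}
\def\Ktop{K^{\mathrm{top}}}
\def\wt{\widetilde}

\begin{document}

\title[The Baum--Connes map for rigid foliations]{The Baum--Connes Map for Riemannian and Transversely Rigid Foliations}
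\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Baum--Connes assembly map, with arbitrary coefficients, is split injective for the holonomy groupoid of every Riemannian foliation, and more generally of every smooth foliation with a rigid transverse geometry. No compactness, completeness or analyticity is assumed. The reason is that these groupoids are amenable at infinity. For Riemannian foliations of closed manifolds we also treat the homotopy groupoid when the generic leaf has exact fundamental group, and we prove the full Baum--Connes conjecture with coefficients in codimension at most three. The Novikov conjecture for foliations follows for all cohomology classes of the groupoids concerned.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we show that the Baum--Connes assembly map for the holonomy groupoid of a Riemannian foliation is split injective, with arbitrary coefficients. Even its rational injectivity is recorded as an open question by Benameur and Heitsch in the introduction to \cite{BH}. The proof applies to a much larger class of foliations. Let $F$ be a smooth foliation of a manifold $M$, let $T$ be a complete transversal, and let $G$ be the \'etale groupoid of germs of holonomy maps of $T$. We call $F$ \emph{transversely rigid} if the holonomy preserves a Riemannian metric on the total space of a suitable principal bundle over $T$ (Definition \ref{rigid}). This is so if the holonomy preserves a Riemannian or pseudo-Riemannian metric, a linear connection, a projective structure, a conformal structure in codimension at least three, or a locally homogeneous structure. The structure is only required to be smooth. It need not be complete, and $M$ need not be compact.

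\medskip\noindent
{\bf Theorem \ref{main}.} {\em Let $F$ be a transversely rigid foliation of a manifold $M$. Then:
\begin{enumerate}
\item $G$ is Hausdorff, and the family of its fibers has finite decomposition complexity;
\item $G$ is strongly amenable at infinity, and $C^*_r(M,F)$ is exact;
\item for every separable $G$-$C^*$-algebra $A$, the assembly map
$$\mu_A:\Ktop_*(G;A)\longrightarrow K_*(A\rtimes_r G)$$
is split injective.
\end{enumerate}}

\medskip
The Novikov conjecture for foliations is usually stated for the homotopy groupoid. For a foliation with one leaf this groupoid is equivalent to an arbitrary finitely presented group, so injectivity for it includes the strong Novikov conjecture for all such groups. We do not prove that. We show that for a Riemannian foliation an assumption on a single group, the fundamental group of the generic leaf, is enough.

\medskip\noindent
{\bf Theorem \ref{homotopy}.} {\em Let $F$ be a Riemannian foliation of a closed connected manifold. If a leaf without holonomy has exact fundamental group, then the homotopy groupoid of $F$, restricted to $T$, is strongly amenable at infinity. Its assembly map is split injective with arbitrary coefficients.}

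\medskip
We also reduce surjectivity to a question about one linear group, which we can answer in low codimension.

\medskip\noindent
{\bf Corollary \ref{three}.} {\em The holonomy groupoid of a Riemannian foliation of codimension at most three of a closed manifold satisfies the Baum--Connes conjecture with coefficients.}

\medskip
As a consequence, the higher signatures $\int_M\L(TF)\cup f^*x$ are leafwise homotopy invariants for \emph{every} class $x$ in the real cohomology of the classifying space of the groupoids in Theorems \ref{main} and \ref{homotopy} (Theorem \ref{novikov}).

\medskip
Here is how these results relate to earlier work. The assembly map and the Novikov conjecture for foliations are due to Baum and Connes \cite{BC1,BC2}. The index of the leafwise signature operator is a leafwise homotopy invariant \cite{KM,HS}, and the difficulty is to recover characteristic numbers from it. Connes \cite{C1} did so for Gelfand--Fuchs classes and for characteristic classes of holonomy equivariant bundles. Benameur and Heitsch \cite{BH} proposed a three step program, based on Haefliger cohomology and on leafwise flat indefinite Hermitian bundles. For Riemannian foliations they proved the homotopy invariance of the twisted higher harmonic signature. The classes reached by these methods are of a special kind.

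Injectivity of the assembly map deals with all classes at once. Tu proved it for hyperbolic foliations \cite{Tu1}, and proved bijectivity for amenable and a-T-menable groupoids \cite{Tu2}. The holonomy groupoid of a Riemannian foliation need not be of either kind, since it can come from a higher rank lattice embedded densely in a compact Lie group. Injectivity is not automatic. It fails for some non-Hausdorff holonomy groupoids \cite{HLS}, and a finitely generated group for which it fails has recently been announced \cite{OA}. For groups of diffeomorphisms, the theorems of Gong, Wu, Xie and Yu \cite{GWY,GWXY} and of Deng and Tian \cite{DT} assume that the group is discrete in a suitable sense. Transversely rigid holonomy is often far from discrete.

Our input on nondiscrete groups is the theorem of Guentner, Higson and Weinberger \cite{GHW} that countable linear groups are exact, in the stronger form due to Guentner, Tessera and Yu \cite{GTY}. For a Riemannian foliation of a closed manifold, Molino's theory \cite{Mol} relates the holonomy to dense subgroups of Lie groups, and this has been used to study the growth of leaves, see \cite{BG}. For an incomplete smooth geometry there is no such structure theory. The local Killing algebras vary from point to point, and the domains of holonomy maps may shrink to nothing. We get around this by working at one scale at a time. After the unbounded part of the holonomy has been removed by a cocycle with values in a Lie group, the germs that can be reached at a fixed scale extend to isometries of balls of a fixed radius. They then fall into finitely many sets, each of which injects into a countable linear group. The radius and the group depend on the scale, which is what decomposition complexity allows. The last step, from amenability at infinity to injectivity, is Higson's argument \cite{Hig}, extended to \'etale groupoids by B\"onicke and Proietti \cite{BP}.

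Section 2 fixes notation and states the results we quote. Section 3 contains a local form of the Myers--Steenrod theorem. In Section 4 we decompose the fibers of $G$. In Section 5 we pass from the fibers to the groupoid and prove the main theorem. Section 6 treats the homotopy groupoid and Section 7 treats surjectivity. Section 8 gives the applications to higher signatures and to groups of automorphisms.

\section{Notation and review}\label{review}

Manifolds are smooth, Hausdorff and second countable. The source and range maps of a groupoid are $s$ and $r$, and $G^x=r^{-1}(x)$. An open bisection of an \'etale groupoid is an open set on which $s$ and $r$ are injective. The holonomy groupoid of $(M,F)$ is Morita equivalent to its restriction $G$ to a complete transversal $T$, and the assembly map is invariant under this equivalence \cite{LG,Tu1}. So we work with $G$ throughout. Its arrows are germs of diffeomorphisms, and $\gamma$ is a germ at $s(\gamma)$ with value $r(\gamma)$.

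\begin{definition}\label{rigid}
Let $G$ be a second countable smooth \'etale groupoid with unit space $T$. A \emph{rigid structure} for $G$ consists of:
\begin{itemize}
\item a closed subgroup $H$ of a Lie group with finitely many components;
\item a principal $H$-bundle $\pi:P\to T$ with a smooth action of $G$ commuting with $H$;
\item a Riemannian metric on $P$ for which each open bisection $U$ acts as an isometry $\pi^{-1}(s(U))\to\pi^{-1}(r(U))$.
\end{itemize}
We require that an arrow whose action has the identity germ at some point of $P$ be a unit. A foliation is \emph{transversely rigid} if its groupoid $G$ has a rigid structure.
\end{definition}

The last requirement is automatic for a groupoid of germs, because $\pi$ is open. The metric need not be complete or $H$-invariant.

\begin{example}\label{examples}
For a Riemannian foliation take $P=T$. If the holonomy preserves a linear connection on $T$, take for $P$ the bundle of linear frames. The canonical form and the connection form give an invariant parallelism of $P$, and hence an invariant metric. This covers transversely affine and pseudo-Riemannian foliations. More generally, suppose that the holonomy preserves a Cartan geometry with an effective model and with structure group $H$ as above. Local automorphisms lift uniquely to the Cartan bundle $P$ and preserve the Cartan connection, which is a parallelism. This covers conformal structures in codimension at least three, projective structures, and structures modeled on a homogeneous space of a connected Lie group.
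\end{example}

We often use the fact that a local isometry of a connected Riemannian manifold is determined by its $1$-jet at one point.

\begin{lemma}\label{hausdorff}
The groupoid $G$ of a transversely rigid foliation is Hausdorff.
\end{lemma}

\begin{proof}
It suffices to show that a limit $\gamma$ of units is a unit. Let $U$ be an open bisection containing $\gamma$, and let $W\subset\pi^{-1}(s(U))$ be a connected open neighborhood of a point over $s(\gamma)$. The units in $U$ form an open set which meets $\pi(W)$. So $U$ acts as the identity on a nonempty open subset of $W$, hence on $W$. Thus $\gamma$ is a unit.
\end{proof}

\subsection*{Metrics on the fibers}
Let $G$ be a second countable Hausdorff \'etale groupoid. Choose compact sets $K_n=K_n^{-1}$, $n\geq1$, with union $G$, so that $K_n\subset\operatorname{int}K_{n+1}$ and $K_mK_n\subset K_{m+n}$. For distinct $\gamma,\eta\in G^x$ set
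$$d(\gamma,\eta)=\min\{n: \gamma^{-1}\eta\in K_n\}.$$
This is a metric on $G^x$ with finite balls, and left translations are isometries. Other choices of the $K_n$ give uniformly coarsely equivalent families $\{G^x\}_{x\in T}$. For a foliation of a closed manifold, the holonomy covers of the leaves are coarsely equivalent to subspaces of the $G^x$.

\subsection*{Metric families}
We follow \cite{GTY}. A family $\cX$ of metric spaces is \emph{bounded} if the diameters of its members are uniformly bounded. It is \emph{$R$-decomposable} over a family $\cY$ if each $X\in\cX$ is the union of two subspaces, each of which is a union of members of $\cY$ at mutual distance at least $R$. The families with \emph{finite decomposition complexity} (FDC) form the smallest class which contains the bounded families and has the following property.
\begin{itemize}
\item[(F1)] If for every $R$ the family $\cX$ is $R$-decomposable over a family with FDC, then $\cX$ has FDC.
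\end{itemize}
A family of maps is \emph{uniformly expansive} if for each $R$ there is an $S$ such that all the maps take pairs at distance at most $R$ to pairs at distance at most $S$. We use the following facts from \cite{GTY}.
\begin{itemize}
\item[(F2)] FDC passes to families of subspaces. If $m$ is fixed and each member of $\cX$ is a union of at most $m$ members of a family with FDC, then $\cX$ has FDC.
\item[(F3)] Let $\cX\to\cY$ be uniformly expansive. If $\cY$ has FDC, and the inverse image of every bounded family of subspaces of $\cY$ has FDC, then $\cX$ has FDC.
\item[(F4)] Proper metric spaces of finite asymptotic dimension have FDC. So do countable subgroups of $\GL_n(\R)$, with any proper left invariant metric.
\item[(F5)] A family with FDC is exact.
\end{itemize}
Here $\cX$ is \emph{exact} if for all $R,\epsilon>0$ every $X\in\cX$ has a partition of unity $(\psi_i)$ with
$$\sum_i|\psi_i(u)-\psi_i(v)|\leq\epsilon\quad\text{whenever } d(u,v)\leq R,$$
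so that all the supports, for all $X$, form a bounded family. For a countable group this is property A, or equivalently exactness of its reduced $C^*$-algebra. Exactness is a coarse invariant, and it satisfies the analogue of (F3), see \cite{DG}. Indeed, pull back a partition of unity from $\cY$, choose partitions of unity on the $R$-neighborhoods of the resulting supports, and take products.

The families in \cite{GTY} are countable, but this plays no role in the proofs of these facts. The reader may also restrict to countable subfamilies, since a family is exact as soon as all its countable subfamilies are.

\subsection*{Amenability at infinity}
The groupoid $G$ is \emph{strongly amenable at infinity} if it acts amenably on a space whose anchor map to $T$ is proper and has a continuous section. Write $G*_rG=\{(\gamma,\eta):r(\gamma)=r(\eta)\}$. A \emph{tube} is a subset of $G*_rG$ whose image under $(\gamma,\eta)\mapsto\gamma^{-1}\eta$ is relatively compact. A kernel on $G*_rG$ is positive definite if its restriction to each $G^x\times G^x$ is. The next two theorems concern second countable Hausdorff \'etale groupoids.

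\begin{theorem}[Anantharaman-Delaroche \cite{AD1,AD2}]\label{ADthm}
The groupoid $G$ is strongly amenable at infinity if and only if there is a sequence of continuous positive definite kernels on $G*_rG$, bounded by $1$ and supported in tubes, which converges to $1$ uniformly on tubes. In that case $C^*_r(G)$ is exact.
\end{theorem}

\begin{theorem}[B\"onicke--Proietti {\cite[Theorem 4.8]{BP}}]\label{BPthm}
If $G$ is strongly amenable at infinity, then $\mu_A$ is split injective for every separable $G$-$C^*$-algebra $A$.
\end{theorem}

\section{Isometries close to the identity}

Let $P$ be a Riemannian manifold and $\Fr(P)$ its orthonormal frame bundle. Local isometries act on frames. Fix a point $o$, a frame $e$ at $o$, and $\delta>0$ such that $\exp_o$ maps the $\delta$-ball of $T_oP$ diffeomorphically onto the metric ball $B(o,\delta)$. Let $\cE$ be the set of local isometries $g:B(o,\delta)\to P$. An element $g\in\cE$ is determined by the frame $ge$.

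The set $\cE$ is not closed under composition, and Killing fields near $o$ need not extend to $B(o,\delta)$. The following lemma holds nevertheless. Its proof is the argument of Cartan's closed subgroup theorem, which Salem \cite{Sal} used for complete pseudogroups.

\begin{lemma}\label{MS}
There are a neighborhood $\cW$ of $e$ in $\Fr(P)$, an integer $n$, and an injective map
$$a:\cE_{\cW}=\{g\in\cE: ge\in\cW\}\longrightarrow\GL_n(\R)$$
such that $a(g)a(g')=a(g'')$ whenever $g,g',g''\in\cE_{\cW}$ and $g\circ g'=g''$ near $o$.
\end{lemma}

\begin{proof}
For $t<\delta$ let $\Kill(t)$ be the Lie algebra of Killing fields on $B(o,t)$. Denote by $\hat X$ the lift of a Killing field $X$ to $\Fr(P)$. The map $X\mapsto\hat X(e)$ is injective on $\Kill(t)$. So restriction to a smaller ball is injective, and $\dim\Kill(t)$ is a bounded monotone function of $t$. Choose $0<t_1<t_2<t_3<\delta$ so that the restriction $\Kill(t_3)\to\Kill(t_1)$ is bijective, and set $\fk=\Kill(t_3)$.

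By the theorems of Ado and Lie, $\fk$ integrates to a local isometric action $\theta$ of a connected Lie subgroup $L\subset\GL_n(\R)$, which we give its Lie group topology. Choose a symmetric neighborhood $\cV$ of $1$ in $L$ so small that:
\begin{itemize}
\item $\theta_b$ is defined on $B(o,t_2)$ for $b\in\cV^2$;
\item $\theta_b\theta_c=\theta_{bc}$ on $B(o,t_1)$ for $b,c\in\cV$;
\item $b\mapsto\theta_be$ is injective on $\cV^2$.
\end{itemize}
Let $\Sigma\subset\Fr(P)$ be a small submanifold through $e$ whose tangent space is complementary to $\{\hat X(e):X\in\fk\}$. Then $(b,\sigma)\mapsto\theta_b\sigma$ is a diffeomorphism from a neighborhood of $(1,e)$ in $\cV\times\Sigma$ onto a neighborhood of $e$.

We claim that if $g\in\cE$ and $ge$ is close enough to $e$, then $ge=\theta_be$ for some $b\in\cV$. If not, there are $g_j\in\cE$ with $g_je=\theta_{b_j}\sigma_j$, where $b_j\to1$, $\sigma_j\to e$ and $\sigma_j\neq e$. For large $j$ the local isometry $h_j=\theta_{b_j^{-1}}\circ g_j$ is defined on $B(o,t_1)$, and $h_je=\sigma_j$. View frames as linear isometries from Euclidean space. For a frame $f$ near $e$, based at $o_f$, set
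$$\Phi(f,x)=\exp_{o_f}\bigl(fe^{-1}\exp_o^{-1}x\bigr),\qquad x\in B(o,t_1).$$
The map $\Phi$ is smooth, $\Phi(e,\cdot)$ is the identity, and the differential of $\Phi(f,\cdot)$ at $o$ takes $e$ to $f$. Local isometries commute with exponential maps, so $h_j=\Phi(\sigma_j,\cdot)$.

In a chart of $\Sigma$, we may assume that $(\sigma_j-e)/|\sigma_j-e|$ converges to a nonzero $v\in T_e\Sigma$. Let $X$ be the derivative of $f\mapsto\Phi(f,\cdot)$ at $e$ in the direction $v$. The pull back of the metric by $\Phi(f,\cdot)$ depends smoothly on $f$, and takes the same value at $e$ and at all the $\sigma_j$. Its derivative in the direction $v$ therefore vanishes, which says that $X\in\Kill(t_1)$. Also $\hat X(e)=v$. Since $X$ extends to an element of $\fk$, this contradicts the choice of $\Sigma$ and proves the claim.

Choose $\cW$, lying over $B(o,t_1)$, small enough for the claim to apply. For $g\in\cE_{\cW}$ let $a(g)$ be the unique element of $\cV$ with $\theta_{a(g)}e=ge$. The map $a$ is injective, and $g=\theta_{a(g)}$ on $B(o,t_2)$. If $g\circ g'=g''$ near $o$, then
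$$\theta_{a(g)a(g')}e=\theta_{a(g)}\theta_{a(g')}e=g(g'e)=g''e=\theta_{a(g'')}e .$$
Hence $a(g)a(g')=a(g'')$.
\end{proof}

\section{Decomposition of the fibers}

In this section $G$ is a Hausdorff \'etale groupoid with a rigid structure $\pi:P\to T$. We first consider the arrows which keep a point of $P$ in a given compact set.

\begin{proposition}\label{compactpart}
Let $Q\subset P$ be compact. For $p\in P$ set
$$Z_p=\{\gamma\in G^{\pi(p)}:\gamma^{-1}p\in Q\}.$$
Then the family $\{Z_p\}_{p\in P}$ has FDC.
\end{proposition}

\begin{proof}
Fix an integer $R\geq 1$. An \emph{$R$-component} of $Z_p$ is a class of the equivalence relation on $Z_p$ generated by $d\leq R$. Distinct $R$-components are more than $R$ apart. By (F1) it suffices to prove that the family of all $R$-components of all the $Z_p$, with the metric induced by $d$, has FDC.

\smallskip\noindent
{\bf Step 1. Extension to balls of a fixed radius.}
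Choose $\delta>0$ so that the closed $\delta$-neighborhood of $Q$ is compact, and so that for each $y\in Q$ the map $\exp_y$ takes the $\delta$-ball diffeomorphically onto $B(y,\delta)$. Consider pairs $(k,y)$ with $k\in G$, $\pi(y)=s(k)$, and $y,ky\in Q$. Call such a pair \emph{extendable} if the germ at $y$ of the action of $k$ extends to an isometry of $B(y,\delta)$ onto $B(ky,\delta)$. The extension is unique. Units, inverses of extendable pairs, and composites of extendable pairs are extendable.

The set of pairs with $k\in K_R$ is compact. So after decreasing $\delta$, each such $k$ lies in an open bisection $U$ with $B(y,\delta)\subset\pi^{-1}(s(U))$. The action of $U$ commutes with exponential maps, so it takes $B(y,\delta)$ onto $B(ky,\delta)$. Thus all pairs with $k\in K_R$ are extendable.

Let $C$ be an $R$-component of $Z_p$. After a left translation we may assume that $p\in Q$ and that $C$ contains the unit $\pi(p)$. For $\gamma\in C$ set $y_\gamma=\gamma^{-1}p\in Q$. The pair $(\gamma,y_\gamma)$ is a composite of pairs with arrows in $K_R$, so it has an extension
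$$\wt\gamma:B(y_\gamma,\delta)\longrightarrow B(p,\delta).$$
For any $\gamma,\eta\in C$, however far apart, the pair $(\gamma^{-1}\eta,y_\eta)$ is extendable, with extension $\wt\gamma^{-1}\wt\eta$.

\smallskip\noindent
{\bf Step 2. A finite partition.}
Cover $Q$ by finitely many balls $B(o_i,\delta/8)$ with $o_i\in Q$, and choose a frame $e_i$ at $o_i$. Lemma \ref{MS}, applied to the ball $B_i=B(o_i,\delta/2)$, gives a neighborhood $\cW_i$ of $e_i$ and a map $a_i$ with values in $\GL_{n_i}(\R)$. Give $\Fr(P)$ its natural Riemannian metric. Local isometries of $P$ preserve it, and the projection to $P$ does not increase lengths. Choose $\epsilon<\delta/8$ so that $\cW_i$ contains the $\epsilon$-ball about $e_i$ for every $i$. Cover the compact set of frames over the closed $\delta/8$-neighborhood of $Q$ by finitely many sets $O_j$ of diameter less than $\epsilon$. None of these choices depends on $C$. Set
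$$C_{ij}=\{\gamma\in C: y_\gamma\in B(o_i,\delta/8)\text{ and }\wt\gamma e_i\in O_j\}.$$
These sets cover $C$. By (F2) it suffices to fix $i$ and $j$ and to show that the family of the $C_{ij}$, as $C$ varies, has FDC.

\smallskip\noindent
{\bf Step 3. A linear cocycle.}
Let $\gamma,\eta\in C_{ij}$. The isometry $\wt\gamma^{-1}\wt\eta$ is defined on $B(y_\eta,\delta)$, which contains $B_i$. The frames $\wt\gamma e_i$ and $\wt\eta e_i$ are joined by a path of length less than $\epsilon$, and this path lies over $B(p,\delta/4)$. Applying $\wt\gamma^{-1}$ to it shows that $\wt\gamma^{-1}\wt\eta e_i\in\cW_i$. So we may define
$$a(\gamma,\eta)=a_i\bigl(\wt\gamma^{-1}\wt\eta\,|\,B_i\bigr)\in\GL_{n_i}(\R).$$
By Lemma \ref{MS},
\begin{equation}\label{cocycle}
a(\gamma,\eta)\,a(\eta,\zeta)=a(\gamma,\zeta),\qquad\gamma,\eta,\zeta\in C_{ij}.
\end{equation}
If $a(\gamma,\eta)=1$, then $\wt\gamma^{-1}\wt\eta$ is the identity on $B_i$, which contains $y_\eta$. So $\gamma^{-1}\eta$ is a unit and $\gamma=\eta$.

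For an integer $S\geq1$, let $A_S$ be the set of all values $a(\gamma,\eta)$ with $d(\gamma,\eta)\leq S$, for all components $C$. We claim that $A_S$ is finite. The set of $(k,y)$ with $k\in K_S$, $\pi(y)=s(k)$ and $y\in\overline{B(o_i,\delta/8)}$ is compact. Cover it by finitely many sets of the form $\{k\in U,\ y\in W\}$, where $U$ is an open bisection and $W$ is a connected open subset of $B_i\cap\pi^{-1}(s(U))$. If an extendable pair $(k,y)$ with $y\in B(o_i,\delta/8)$ lies in such a set, its extension agrees with the action of $U$ near $y$, hence on all of $W$. As $B_i$ is connected, the restriction of the extension to $B_i$ is determined by $U$ and $W$. Applying this to the pairs $(\gamma^{-1}\eta,y_\eta)$ proves the claim.

\smallskip\noindent
{\bf Step 4. Conclusion.}
Let $\Gamma\subset\GL_{n_i}(\R)$ be the countable group generated by all the $A_S$, with a proper left invariant metric. It does not depend on $C$. In each nonempty $C_{ij}$ pick a point $\gamma_0$, and consider the map
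$$C_{ij}\longrightarrow\Gamma,\qquad\eta\longmapsto a(\gamma_0,\eta).$$
By \eqref{cocycle} we have $a(\gamma_0,\gamma)^{-1}a(\gamma_0,\eta)=a(\gamma,\eta)$. So these maps are injective, and they are uniformly expansive because the $A_S$ are finite. The inverse image of a bounded family of subsets of $\Gamma$ consists of sets of uniformly bounded cardinality, so it has FDC by (F2). The group $\Gamma$ has FDC by (F4). Now (F3) completes the proof.
\end{proof}

\begin{theorem}\label{fibers}
If a Hausdorff \'etale groupoid $G$ has a rigid structure, then the family $\{G^x\}_{x\in T}$ has FDC.
\end{theorem}

\begin{proof}
Choose a section $\sigma:T\to P$, not necessarily continuous, which takes compact sets to relatively compact sets. Define $c:G\to H$ by
$$\gamma\,\sigma(s(\gamma))=\sigma(r(\gamma))\,c(\gamma).$$
Then $c(\gamma\eta)=c(\gamma)c(\eta)$. Since $H$ acts properly on $P$, each $c(K_n)$ is relatively compact. So the maps $c:G^x\to H$ are uniformly expansive for a proper left invariant metric on $H$. Connected Lie groups have finite asymptotic dimension \cite{CG}. Hence so does $H$, and $H$ has FDC by (F4).

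By (F3) it remains to show that for each compact $B\subset H$ the family of sets
$$Y_{x,h}=\{\gamma\in G^x:c(\gamma)\in hB\},\qquad x\in T,\ h\in H,$$
has FDC. Fix $R$, and let $Q$ be the closure of $\sigma(r(K_R))B^{-1}$, a compact subset of $P$. Set $p=\sigma(x)h$. For $\gamma\in Y_{x,h}$,
$$\gamma^{-1}p=\sigma(s(\gamma))\,c(\gamma)^{-1}h\in\sigma(s(\gamma))B^{-1}.$$
So $\gamma\in Z_p$ if $s(\gamma)\in r(K_R)$. If $s(\gamma)\notin r(K_R)$, then $\gamma$ is at distance greater than $R$ from every other point of $G^x$. Thus the family $\{Y_{x,h}\}$ is $R$-decomposable over a family consisting of points and of subspaces of the $Z_p$. Proposition \ref{compactpart} and (F1) give the result.
\end{proof}

\section{Amenability at infinity and injectivity}

Theorem \ref{fibers} gives partitions of unity on the separate fibers, with no continuity in the transverse direction. For a Hausdorff groupoid continuity can be restored. For groups, the next proposition is due to Higson and Roe \cite{HR}.

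\begin{proposition}\label{continuity}
Let $G$ be a second countable Hausdorff \'etale groupoid. If the family $\{G^x\}$ is exact, then $G$ is strongly amenable at infinity.
\end{proposition}

\begin{proof}
Fix an integer $R\geq1$ and $\epsilon>0$. Take the partitions of unity given by exactness, and move the mass of each function to a chosen point of its support. This gives an integer $S$, and for each $x$ a function $\xi^x\geq0$ on $G^x\times G^x$, with the following properties. Each $\xi^x(\gamma,\cdot)$ is a probability measure on the $S$-ball about $\gamma$, and
$$\|\xi^x(\gamma,\cdot)-\xi^x(\gamma',\cdot)\|_1\leq\epsilon\quad\text{if }d(\gamma,\gamma')\leq R.$$

Let $D\subset G$ be compact. We first construct a continuous function $\xi^D\geq 0$ on $\{(\gamma,\eta)\in G*_rG:\gamma\in D\}$ such that:
\begin{itemize}
\item[(a)] $\xi^D(\gamma,\cdot)$ is a probability measure on the $(S+1)$-ball about $\gamma$;
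\item[(b)] $\|\xi^D(\gamma,\cdot)-\xi^D(\gamma',\cdot)\|_1\leq\epsilon$ if $\gamma,\gamma'\in D$ and $\gamma^{-1}\gamma'\in K_R$.
\end{itemize}
Given $x\in T$, let $J$ be the $S$-neighborhood of $D\cap G^x$ in $G^x$. It is finite. Choose an open neighborhood $U$ of $x$ and continuous sections $b_\gamma:U\to G$ of $r$ with $b_\gamma(x)=\gamma$, for $\gamma\in J$. Since $G$ is Hausdorff, we may shrink $U$ so that for all $y\in U$ and $\gamma,\eta\in J$:
\begin{itemize}
\item $b_\gamma(y)\neq b_\eta(y)$ if $\gamma\neq\eta$;
\item every element of $D\cap G^y$ is $b_\alpha(y)$ for some $\alpha\in D\cap G^x$;
\item $b_\gamma(y)^{-1}b_\eta(y)\in K_{S+1}$ if $\gamma^{-1}\eta\in K_S$;
\item $b_\gamma(y)^{-1}b_\eta(y)\notin K_R$ if $\gamma^{-1}\eta\notin K_R$.
\end{itemize}
For $\gamma\in D\cap G^x$ and $\eta\in J$ set $\xi^U(b_\gamma(y),b_\eta(y))=\xi^x(\gamma,\eta)$, and let $\xi^U(b_\gamma(y),\cdot)$ vanish at the other points of $G^y$. Each $b_\eta(U)$ is open and closed in $r^{-1}(U)$, so $\xi^U$ is locally constant. It satisfies (a) and (b) over $U$. Choose a locally finite partition of unity $(\psi_U)$ on $T$ subordinate to such sets $U$. Then $\xi^D(\gamma,\eta)=\sum_U\psi_U(r(\gamma))\,\xi^U(\gamma,\eta)$ has the required properties.

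Next we interpolate slowly between these functions as $D$ grows. Choose continuous functions $f_j:G\to[0,1]$, equal to $0$ on $K_j$ and to $1$ outside $K_{j+1}$, and set $\ell=\sum_jf_j$. The function $\ell$ is continuous. If $|\gamma|=\min\{n:\gamma\in K_n\}$, then $|\gamma|-2\leq\ell(\gamma)\leq|\gamma|-1$. So $\ell$ is proper, and $|\ell(\gamma k)-\ell(\gamma)|\leq R+1$ for $k\in K_R$. For $n\geq0$ set
$$\chi_n=\max\Bigl(0,\,1-\Bigl|\frac{\epsilon\,\ell}{R+1}-n\Bigr|\Bigr).$$
The $\chi_n$ form a locally finite partition of unity on $G$ with compact supports, and $\sum_n|\chi_n(\gamma)-\chi_n(\gamma k)|\leq2\epsilon$ for $k\in K_R$. Let $D_n$ be a compact set whose interior contains $\supp\chi_n$ and $(\supp\chi_n)K_R$. The function
$$\xi(\gamma,\eta)=\sum_n\chi_n(\gamma)\,\xi^{D_n}(\gamma,\eta)$$
is continuous on $G*_rG$. It satisfies (a) for all $\gamma\in G$, and it satisfies (b) for all $\gamma,\gamma'\in G$ with $3\epsilon$ in place of $\epsilon$.

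Finally choose a compactly supported continuous $\chi:T\to[0,1]$ equal to $1$ on $r(K_R)=s(K_R)$, and set
$$\kappa(\gamma,\gamma')=\chi(s(\gamma))\,\chi(s(\gamma'))\sum_\eta\xi(\gamma,\eta)^{1/2}\,\xi(\gamma',\eta)^{1/2}.$$
By (a) the sum is locally finite. So $\kappa$ is a continuous positive definite kernel, bounded by $1$. If $\kappa(\gamma,\gamma')\neq0$, then $\gamma^{-1}\gamma'\in K_{2S+2}\cup\supp\chi$, so $\kappa$ is supported in a tube. If $\gamma^{-1}\gamma'\in K_R$, then
$$1-\kappa(\gamma,\gamma')=\tfrac12\|\xi(\gamma,\cdot)^{1/2}-\xi(\gamma',\cdot)^{1/2}\|_2^2\leq\tfrac12\|\xi(\gamma,\cdot)-\xi(\gamma',\cdot)\|_1\leq\tfrac32\epsilon .$$
Let $R\to\infty$ and $\epsilon\to0$, and apply Theorem \ref{ADthm}.
\end{proof}

\begin{theorem}\label{main}
Let $F$ be a transversely rigid foliation of a manifold $M$. Then:
\begin{enumerate}
\item $G$ is Hausdorff, and the family of its fibers has finite decomposition complexity;
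\item $G$ is strongly amenable at infinity, and $C^*_r(M,F)$ is exact;
\item for every separable $G$-$C^*$-algebra $A$, the assembly map $\mu_A$ is split injective.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (1) is Lemma \ref{hausdorff} and Theorem \ref{fibers}. By (F5) and Proposition \ref{continuity}, $G$ is strongly amenable at infinity. So $C^*_r(G)$ is exact by Theorem \ref{ADthm}, and so is the Morita equivalent algebra $C^*_r(M,F)$. Part (3) follows from Theorem \ref{BPthm}.
\end{proof}

\section{The homotopy groupoid}

In this section $F$ is a Riemannian foliation of a closed connected manifold $M$. Let $\Pi$ be the restriction to $T$ of its homotopy groupoid. It is a second countable \'etale groupoid, and the holonomy homomorphism $\phi:\Pi\to G$ is a surjective local homeomorphism. Its kernel $\cN$ is open and closed in $\Pi$. It is a bundle of groups over $T$, whose fiber $\cN_x$ is the fundamental group of the holonomy cover of the leaf through $x$.

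It is a standard consequence of Reinhart's theorem \cite{Rei} that $\cN$ is locally trivial. We recall why. Choose a bundle-like metric on $M$. There is a $\delta>0$ with the following property. If $v$ is a normal field of length less than $\delta$ along a leafwise path, and $v$ is parallel for the holonomy, then $\exp(v)$ is again a leafwise path. This construction carries leafwise homotopies to leafwise homotopies, and loops with trivial holonomy to loops with trivial holonomy. It is inverted by running the normal geodesics backwards. So over the normal $\delta$-disc at $x$ it identifies $\cN$ with the product of the disc and $\cN_x$.

In particular $\cN$ is Hausdorff, and therefore so is $\Pi$. Since $M$ is connected, all the $\cN_x$ are isomorphic to one group $N$. This is the fundamental group of any leaf without holonomy.

\begin{theorem}\label{homotopy}
If $N$ is exact, then $\Pi$ is strongly amenable at infinity, and its assembly map is split injective with arbitrary coefficients.
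\end{theorem}

\begin{proof}
Choose compact sets $K'_n\subset\Pi$ as in Section \ref{review}. We first check that the family of subspaces $\cN_y\subset\Pi^y$ is exact. Fix $R$. If $y\notin r(K'_R)$, distinct points of $\cN_y$ are more than $R$ apart, and we use the partition into points. The set $r(K'_R)$ is covered by finitely many compact sets over which $\cN$ is trivial, and $\cN$ is closed in $\Pi$. So the $\cN_y$ with $y\in r(K'_R)$ are uniformly coarsely equivalent to $N$, which is exact.

The maps $\phi:\Pi^x\to G^x$ are uniformly expansive, and the family $\{G^x\}$ is exact by Theorem \ref{main}. Fix $S$, and choose a compact $L\subset\Pi$ with $\phi(L)\supset K_S$. Let $\alpha\in\Pi^x$ and $y=s(\alpha)$. The inverse image of the $S$-ball about $\phi(\alpha)$ is contained in $\alpha\cN_y\cup\alpha\cN_yL$. This set lies within a distance of $\alpha\cN_y$ which depends only on $L$, and $\alpha\cN_y$ is isometric to $\cN_y$. So these inverse images form an exact family. By the analogue of (F3) for exactness, $\{\Pi^x\}$ is exact. Now apply Proposition \ref{continuity} and Theorem \ref{BPthm}.
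\end{proof}

The hypothesis holds, for instance, if the generic leaf is simply connected, or if its fundamental group is amenable, linear or hyperbolic. Nothing is assumed about $\pi_1(M)$.

\section{Bijectivity of the assembly map}

Again $F$ is a Riemannian foliation of a closed connected manifold. We take $T$ to be a disjoint union of discs, and use the following part of Molino's theory, see \cite{Mol,Hae,Sal}. There is a locally constant $G$-invariant sheaf $\cC$ of Lie algebras of Killing fields on $T$. Its stalk $\fg$ is the \emph{structure algebra} of $F$. Given $o\in T$ and a neighborhood of $0$ in $\cC_o$, every $\gamma\in G$ whose $1$-jet is close enough to the $1$-jet of the identity at $o$ is a germ of $\exp X$ for some $X$ in that neighborhood.

Trivialize $\cC$ over $T$, and let $\fs$ be the quotient of $\fg$ by its radical. The action of $G$ on $\cC$ gives a locally constant homomorphism
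$$\rho:G\longrightarrow\Aut(\fg)\longrightarrow\Aut(\fs).$$
Let $\Lambda$ be the group generated by the values of $\rho$. It is a countable linear group.

For second countable Hausdorff \'etale groupoids, amenability is equivalent to nuclearity of the reduced $C^*$-algebra \cite{ADR}. Nuclearity is Morita invariant, and an algebra generated by nuclear ideals is nuclear. So amenability is \emph{local}: it holds if the unit space is covered by open sets with amenable reductions.

\begin{lemma}\label{amenable}
For every finite subgroup $\Theta\subset\Lambda$, the groupoid $G_\Theta=\rho^{-1}(\Theta)$ is amenable.
\end{lemma}

\begin{proof}
Let $e\in\Fr(T)$ be a frame at $o$. Integrate $\cC_o$ to a local action $\theta$ of a connected Lie group $L$ with Lie algebra $\fg$. Choose neighborhoods $\cV$ of $1$ in $L$ and $W$ of $e$ in $\Fr(T)$ so that $b\mapsto\theta_bf$ is injective on $\cV^2$ for all $f\in W$, and $\theta_b\theta_c=\theta_{bc}$ near $o$ for $b,c\in\cV$. Shrink $W$ so that whenever $f$ and $\gamma f$ lie in $W$, the arrow $\gamma$ is a germ of $\theta_b$ for some $b\in\cV$. This $b$ is unique. It defines a locally constant homomorphism
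$$b:(G_\Theta\ltimes\Fr(T))|_W\longrightarrow L,$$
whose kernel is the unit space.

The map $\theta_b$ acts on $\cC$ by $\operatorname{Ad}(b)$. So the values of $b$ lie in the inverse image of $\Theta$ under $L\to\Aut(\fs)$. The kernel of $L\to\Aut(\fs)$ is solvable, being an extension of the center of $L/\operatorname{Rad}(L)$ by $\operatorname{Rad}(L)$. Hence the values of $b$ generate a countable amenable group. An \'etale groupoid which has a continuous homomorphism with amenable kernel to a countable amenable group is amenable \cite{RW}. By locality, $G_\Theta\ltimes\Fr(T)$ is amenable. Averaging over the orthogonal group gives a conditional expectation from its reduced $C^*$-algebra onto $C^*_r(G_\Theta)$, which is therefore nuclear.
\end{proof}

\begin{theorem}\label{reduction}
If $\Lambda$ satisfies the Baum--Connes conjecture with coefficients, then so does $G$.
\end{theorem}

\begin{proof}
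We replace $G$ by the Morita equivalent groupoid $G'=\Lambda\times G\times\Lambda$ over $\Lambda\times T$, in which $(\lambda,\gamma,\nu)$ goes from $(\nu,s(\gamma))$ to $(\lambda,r(\gamma))$. Define $\rho':G'\to\Lambda$ by $\rho'(\lambda,\gamma,\nu)=\lambda\rho(\gamma)\nu^{-1}$. For a subgroup $\Theta\subset\Lambda$ set $G'_\Theta=\rho'^{-1}(\Theta)$, an open subgroupoid. Its reduction to $\{\lambda\}\times T$ is $G_{\lambda^{-1}\Theta\lambda}$. So $G'_\Theta$ is amenable for finite $\Theta$, by Lemma \ref{amenable} and locality.

The sets $u_\omega=\{(\omega\lambda,x,\lambda):\lambda\in\Lambda,\ x\in T\}$, for $\omega\in\Lambda$, are global bisections of $G'$. They satisfy $u_\omega u_{\omega'}=u_{\omega\omega'}$ and $\rho'(u_\omega)=\omega$. So $G'_\Theta$ is the semidirect product of $G'_{\{1\}}$ by $\Theta$. For a $G'$-algebra $A$, the group $\Lambda$ therefore acts on $B=A\rtimes_rG'_{\{1\}}$, and
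\begin{equation}\label{semidirect}
B\rtimes_r\Theta\cong A\rtimes_rG'_\Theta\qquad\text{for every subgroup }\Theta\subset\Lambda .
\end{equation}

Call $A$ \emph{weakly contractible} if its restriction to every proper open subgroupoid is zero in equivariant $KK$-theory. By the main theorems of \cite{BP}, weakly contractible algebras have vanishing topological $K$-theory. Moreover, every separable algebra $A$ lies in an exact triangle $P(A)\to A\to N(A)$ with $N(A)$ weakly contractible, and the first map induces $\mu_A$ on the $K$-theory of reduced crossed products. So it suffices to prove that $K_*(A\rtimes_rG')=0$ when $A$ is weakly contractible.

For such an $A$ and finite $\Theta$, the restriction of $A$ to the open subgroupoid $G'_\Theta$ is again weakly contractible. Amenable groupoids satisfy the Baum--Connes conjecture with coefficients \cite{Tu2}. So by \eqref{semidirect},
$$K_*(B\rtimes\Theta)\cong\Ktop_*(G'_\Theta;A)=0 .$$
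Since this holds for all finite $\Theta$, the going-down principle \cite{CEO,MN} gives $\Ktop_*(\Lambda;B)=0$. By the hypothesis and \eqref{semidirect}, $K_*(A\rtimes_rG')\cong K_*(B\rtimes_r\Lambda)=0$.
\end{proof}

\begin{corollary}\label{three}
If all simple factors of $\fs\otimes\C$ are isomorphic to $\mathfrak{sl}_2(\C)$, then $G$ satisfies the Baum--Connes conjecture with coefficients. This is the case for every Riemannian foliation of codimension at most three of a closed manifold.
\end{corollary}

\begin{proof}
A subgroup of finite index of $\Lambda$ lies in a product of copies of $\operatorname{PSL}_2(\C)$. Countable subgroups of $\operatorname{SL}_2(\C)$ are a-T-menable \cite{GHW}. This property passes to quotients by finite normal subgroups, to finite products, to subgroups, and to overgroups of finite index. So $\Lambda$ is a-T-menable, and it satisfies the conjecture with coefficients by Higson and Kasparov \cite{HK}. Theorem \ref{reduction} applies.

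In codimension $q$ we have $\dim\fg\leq q(q+1)/2$, which is at most $6$ for $q\leq3$. Every complex simple Lie algebra other than $\mathfrak{sl}_2(\C)$ has dimension at least $8$.
\end{proof}

\begin{remark}
This argument stops at codimension three. There are cocompact lattices $\Gamma$ in $\operatorname{SO}(3,2)$ which embed densely in $\operatorname{SO}(5)$ by Galois conjugation. Suspending the action on the sphere gives a Riemannian foliation of codimension four with $G=\Gamma\ltimes S^4$. Theorem \ref{main} gives injectivity for it, but we do not prove surjectivity.
\end{remark}

\section{Consequences of the Main Theorem}

We begin with the Novikov conjecture for foliations, in the form stated in \cite{BH}. Let $M$ and $M'$ be closed connected oriented manifolds with oriented foliations $F$ and $F'$ of even dimension. Let $\varphi:M'\to M$ be a smooth leafwise homotopy equivalence which preserves the orientations of the manifolds and of the leaves. Denote by $\L$ the Hirzebruch class.

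\begin{theorem}\label{novikov}
Suppose that either
\begin{itemize}
\item[(i)] $F$ is transversely rigid and $\bG=G$, or
\item[(ii)] $F$ is Riemannian, its leaves without holonomy have exact fundamental group, and $\bG=\Pi$.
\end{itemize}
Let $f:M\to B\bG$ be the classifying map. Then for every $x\in H^*(B\bG;\R)$,
$$\int_M\L(TF)\cup f^*x=\int_{M'}\L(TF')\cup(f\circ\varphi)^*x .$$
\end{theorem}

\begin{proof}
This is the usual consequence of injectivity. We give the argument because $\bG$ may have torsion. We may assume that $x$ is homogeneous. After multiplying $M$ and $M'$ by a circle foliated by points, and $x$ by the fundamental class of the circle, we may assume that the codimension is even. Then only classes $x$ of even degree matter.

Let $Z_M\to M$ be the principal $\bG$-bundle defined by $F$, and let $Z_{M'}$ be its pull back by $\varphi$. The map $\varphi$ is transverse to $F$ and induces an equivalence of the groupoids of $F'$ and $F$, compare \cite[Section 6]{BH}. So the anchor maps $Z_M\to T$ and $Z_{M'}\to T$ are submersions whose fibers cover the leaves. The leafwise signature operators define classes
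$$[D]\in KK^{\bG}(C_0(Z_M),C_0(T)),\qquad[D']\in KK^{\bG}(C_0(Z_{M'}),C_0(T)).$$
Their indices in $K_0(C^*_r(\bG))$ agree \cite{KM,HS}. By Theorem \ref{main} or Theorem \ref{homotopy}, they define the same element of $\Ktop_0(\bG)$. So there is a cocompact proper $\bG$-space $Z$, receiving equivariant maps from $Z_M$ and $Z_{M'}$, such that $[D]$ and $[D']$ have the same image in $KK^{\bG}(C_0(Z),C_0(T))$.

The cohomology of $B\bG$ is the sheaf cohomology of $\bG$ \cite{Moe}, so $x$ pulls back to a class of the groupoid $\bG\ltimes Z$. This groupoid is proper and \'etale, hence locally equivalent to an action of a finite group. Its real cohomology is therefore the \v Cech cohomology of the compact space $Y=Z/\bG$. We obtain a class $y\in\check H^{\mathrm{ev}}(Y;\R)$ which pulls back to $f^*x$ on $M$ and to $(f\circ\varphi)^*x$ on $M'$. Write $y=\sum_jt_j\ch(E_j)$, with $t_j\in\R$ and $E_j$ vector bundles on $Y$.

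Each $E_j$ lifts to an equivariant bundle on $Z$, and so acts on $KK^{\bG}(C_0(Z),C_0(T))$. Thus the two signature operators, twisted by the pull backs of $E_j$, have the same index in $K_0(C^*_{\max}(\bG))$, and hence in $K_0(C^*_r(G))$. Connes' theorem on the transverse fundamental class (\cite{C1}, \cite[Section III.7]{C2}) gives an additive map $K_0(C^*_r(G))\to\C$ which takes these two indices to
$$\int_M\widehat\L(TF)\cup\ch(E_j)\qquad\text{and}\qquad\int_{M'}\widehat\L(TF')\cup\ch(E_j).$$
Here $\widehat\L=\prod_ix_i/\tanh(x_i/2)$. Multiply by $t_j$ and sum over $j$. In each degree $\widehat\L$ is a nonzero constant multiple of $\L$, and $x$ is homogeneous, so the theorem follows.
\end{proof}

Our last application concerns groups. The automorphism group of a rigid geometry on a closed manifold is a Lie group, but it may have infinitely many components. So the results of \cite{GHW,GTY} do not apply to it directly.

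\begin{theorem}\label{groups}
Let $X$ be a closed connected manifold with one of the smooth structures listed in Example \ref{examples}, for instance a linear connection or a pseudo-Riemannian metric. Then every countable group $\Gamma$ of diffeomorphisms of $X$ preserving the structure has finite decomposition complexity.
\end{theorem}

\begin{proof}
The group $\Gamma$ acts isometrically on the principal bundle $P$. Suppose that $\gamma\in\Gamma$ acts as the identity near a point of $P$. Then it acts as the identity on a component of $P$. That component projects onto $X$, so $\gamma=1$. Thus the Hausdorff groupoid $\Gamma\ltimes X$ has a rigid structure. As $X$ is compact, its fibers are coarsely equivalent to $\Gamma$. Apply Theorem \ref{fibers}.
\end{proof}

In particular such groups are exact and satisfy the Novikov conjecture \cite{Hig}. By \cite{GTY}, a closed aspherical manifold whose fundamental group is one of them satisfies the stable Borel conjecture.

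\end{document}
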